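\documentclass[11pt]{amsart}
\usepackage{amssymb,hyperref}

\newcommand\C{\mathbb C}
\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\PP{\mathbb P}
\newcommand\TT{\mathbb T}
\newcommand\bS{\mathbb S}
\newcommand\cO{\mathcal O}
\newcommand\cH{\mathcal H}
\newcommand\cM{\mathcal M}
\newcommand\cY{\mathcal Y}
\newcommand\cV{\mathcal V}
\newcommand\vir{\mathrm{vir}}
\newcommand\se{\mathrm{sec}}
\newcommand\spin{\mathrm{spin}}
\newcommand\Ob{\mathrm{Ob}}
\newcommand\rk{\operatorname{rank}}
\newcommand\End{\operatorname{End}}
\newcommand\Ext{\operatorname{Ext}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\ch{\operatorname{ch}}
\newcommand\ord{\operatorname{ord}}
\newcommand\length{\operatorname{length}}
\newcommand\coker{\operatorname{coker}}
\renewcommand\Re{\operatorname{Re}}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem*{cor*}{Corollary}
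\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rmk}[equation]{Remark}

\title{A second virtual class for Calabi-Yau 4-folds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A moduli space of sheaves on a Calabi-Yau 4-fold has a virtual class in its real virtual dimension $v$, which is torsion when $v$ is odd. We construct a second deformation invariant class, of dimension $v+1$. It exists for either parity and needs no orientation. For spin moduli spaces with $v=0$ it shows that the numbers of positive and negative points are separately invariant mod 2. We compute the contributions of isolated points algebraically, and give a projective Calabi-Yau 4-fold on which the new class is nonzero while the Borisov-Joyce, Oh-Thomas and reduced classes vanish.
\end{abstract}
\maketitle

Let $M$ be a projective moduli space of stable sheaves on a Calabi-Yau 4-fold $(X,\Omega)$. Locally $M$ is cut out of a smooth variety $Y$ by an isotropic section $s$ of an orthogonal bundle $(E,q)$ \cite{BBJ}. Its real virtual dimension is
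$$
v\ =\ 2\dim Y-\rk E.
$$
Write $E=E_\R\oplus iE_\R$ with $q$ positive definite on $E_\R$. Then $\Re s$ has the same zeros as $s$, and perturbing it gives the virtual class of \cite{BJ,OT1}. For odd $v$ this class is 2-torsion \cite{OT2}, so the usual invariants vanish in half of all cases.

But $\Re s$ forgets something. The simplest example has $Y$ a point, $E=\C$ and $s=0$, so $v=-1$. Any perturbation of the real equation removes the zero. Yet an isotropic perturbation satisfies $s^2=0$, so \emph{the zero cannot be removed}. To detect this, consider all of the real sections
$$
\Re\big(e^{i\theta}s\big),\qquad 0\le\theta\le\pi .
$$
They correspond to the circle of holomorphic volume forms $e^{2i\theta}\Omega$. The last is minus the first, so together they form a section of the M\"obius band. A generic such section has an odd number of zeros.

We show that this mechanism works for every $M$, however singular, and gives invariants which the existing theory does not see. We first recall that theory, and then list the properties of the new class.

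\section{The first virtual class}\label{first}

We work with the following data, which we call an \emph{isotropic obstruction theory} on a complex projective scheme $M$.
\begin{itemize}
\item A perfect complex $\TT$ of amplitude $[0,2]$ and rank $v$.
\item A symmetric isomorphism $\mathsf q\colon\TT\to\TT^\vee[-2]$.
\item A map $\phi\colon\TT^\vee\to\tau^{\ge-1}\mathbb L_M$ which is bijective on $h^0$ and onto on $h^{-1}$.
\item For each $x\in M$, the quadratic form on $H^1(\TT|_x)$ is required to vanish on the image of the fibre of the intrinsic normal cone.
\end{itemize}
Every projective $(-2)$-shifted symplectic derived scheme has one, as do projective moduli spaces of stable sheaves and pairs on Calabi-Yau 4-folds \cite{BBJ,OT1,BKP}. A \emph{chart} $(Y,E,s)$ with $Z(s)=M$ gives one with $\TT=\{T_Y\to E\to T_Y^*\}|_M$.

A \emph{family} is a projective morphism $\cM\to B$ with a relative obstruction theory of this kind whose relative cone is isotropic. The base $B$ is a connected Euclidean open subset of a possibly reducible variety. Exact $(-2)$-shifted symplectic fibrations are families, by the relative Darboux theorem \cite[Theorem B]{Pa}. For sheaves on varying Calabi-Yau 4-folds, exactness holds along loci where the Chern character stays Hodge \cite[Theorem D]{Pa}.

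\medskip\noindent
\textbf{(V1) Virtual class.} An orientation defines $[M]^\vir\in H_v(M,\Z)$ \cite{BJ}. After inverting 2 it is the class of an algebraic cycle \cite{OT1,OT2}.

\smallskip\noindent
\textbf{(V2) Odd virtual dimension.} If $v$ is odd then $[M]^\vir$ is 2-torsion \cite{OT2}.

\smallskip\noindent
\textbf{(V3) Reduction.} If the Hodge locus of $\ch_2$ has Zariski tangent space of codimension $\rho$, there is a reduced isotropic obstruction theory of rank $v+\rho$ \cite[Theorem 1.6]{BKP}. Its algebraic virtual cycle is zero if $v+\rho$ is odd.

\smallskip\noindent
\textbf{(V4) Isolated zeros.} Let $(Y,E,s)$ be an oriented chart with $\dim Y=n$, $\rk E=2n$ and $Z(s)$ supported at one point. Let $\cH^\pm$ be the cohomology of the 2-periodic complex given by Clifford multiplication by $s$. Kool, Oh, Rennemo and Thomas \cite{KORT} show that
$$
\deg\,[M]^\vir\ =\ \length\cH^+-\length\cH^-.
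$$

\medskip
The paper \cite{KORT} is our starting point. For $n\ge3$ it places the class of $s$ on a small sphere in the group
\begin{equation}\label{pi}
\pi_{2n-1}\big(\widetilde Q\big)\ =\ (\Z\lambda_+\oplus\Z\lambda_-)\big/(2\lambda_++2\lambda_-)\ \cong\ \Z\oplus\Z/2 .
\end{equation}
Here $\widetilde Q$ is the space of unit isotropic vectors, and $\lambda_\pm$ are the classes of positive and negative simple zeros. The authors deduce a parity constraint on perturbations of zero-dimensional moduli spaces. They identify the refined class algebraically when $n=2$, and note that they know no analogue of their formulae in odd rank.

The topology behind \eqref{pi} is the classical theory of 2-frame fields, due to E.~Thomas, Atiyah-Dupont and Koschorke \cite{Th,AD,Ko}. In particular, Koschorke studies such fields through the zeros of a section over the real projective line of their linear combinations. Our task is to carry this over to moduli spaces, which come with no global chart and no frame field. We use real parts on the isotropic cone as in \cite{OT2}, and specialisation to the cone in the spirit of \cite{Le}.

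\section{The second virtual class}\label{second}

We need some notation.
\begin{itemize}
\item $\bS=\R/\pi\Z$, with its bounding spin structure.
\item $\ell\to\bS$ is the M\"obius bundle. Its sections are the real functions with $f(\theta+\pi)=-f(\theta)$.
\item $\mathfrak N_*$ and $\Omega^\spin_*$ denote unoriented and spin bordism.
\item $\TT_\R$ is the real virtual tangent bundle of $M$, defined in \eqref{TR}. It has rank $v$, and in a chart it is $T_Y-E_\R$.
\end{itemize}
A \emph{spin structure} on $M$ is an orientation and spin structure on $\TT_\R$. (Kuhn \cite{Ku} studies an algebraic notion of spin structure on complexes, which we do not use.)

\begin{thm}\label{A}
Every projective scheme $M$ with an isotropic obstruction theory of rank $v$ carries a canonical class
$$
[M]^\se\ \in\ \mathfrak N_{v+1}(M),
$$
and hence one in $H_{v+1}(M,\Z/2)$. If $v$ is even, a spin structure lifts it to $\Omega^\spin_{v+1}(M)$. It has the properties \textup{(S1)--(S6)} below.
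\end{thm}

Pushing forward to a point defines two numbers,
\begin{align*}
\mu(M)&\in\mathfrak N_0=\Z/2&&\text{if }v=-1,\\
\nu(M)&\in\Omega_1^\spin=\Z/2&&\text{if $v=0$ and $M$ is spin.}
\end{align*}

\medskip\noindent
\textbf{(S1) Deformation invariance.} In a family $\cM\to B$ the image of $[M_b]^\se$ in $\mathfrak N_{v+1}(\cM)$ is independent of $b$. The same holds in $\Omega^\spin_{v+1}(\cM)$ if $v$ is even and the relative $\TT_\R$ is given a spin structure.

\smallskip\noindent
\textbf{(S2) Charts.} If $M$ has a global chart $(Y,E,s)$, then $[M]^\se$ is represented by the zeros of a small generic perturbation of
$$
\Re\big(e^{i\theta}s\big)\ \in\ \Gamma\big(\bS\times Y,\,E_\R\otimes\ell\big).
$$
If $M$ is smooth with obstruction bundle $\Ob=h^1(\TT)$, we may take $(Y,E,s)=(M,\Ob,0)$.

\smallskip\noindent
\textbf{(S3) Normal cone.} Let $c_F(M)$ be Fulton's Chern class \cite[Example 4.2.6]{Fu} and $w$ the total Stiefel-Whitney class. In $H_{v+1}(M,\Z/2)$,
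$$
[M]^\se\ =\ \big\{w(\TT_\R)^{-1}\cap c_F(M)\big\}_{v+1}.
$$

\smallskip\noindent
\textbf{(S4) Odd rank Hopf index.} Suppose $v=-1$ and $\dim M=0$. Let $e(I_x)$ be the Hilbert-Samuel multiplicity at $x$ of the ideal of $M$ in a smooth ambient space. Then
$$
\mu(M)\ =\ \sum_{x\in M}e(I_x)\pmod 2 .
$$

\smallskip\noindent
\textbf{(S5) Simple zeros.} Suppose $v=0$ and $M$ consists of $n_+$ positive and $n_-$ negative reduced points. Then
$$
\nu(M)\ =\ n_-\pmod2 .
$$

\smallskip\noindent
\textbf{(S6) Clifford complex.} In the setting of (V4), $\nu(M)=\length\cH^-\pmod2$. For $n\ge3$ the class of $s$ in \eqref{pi} is
$$
(\length\cH^+)\,\lambda_+\ +\ (\length\cH^-)\,\lambda_-\,.
$$

\medskip
Thus (S6) extends formula (RH7) of \cite{KORT} from $n=2$ to all dimensions, and (S4) is an odd rank analogue. Formula (S3) is modelled on Siebert's formula for Behrend-Fantechi classes \cite{Si}. Theorem~\ref{A} also applies to the reduced theories (V3), where it gives a class of dimension $v+\rho+1$.

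\begin{cor*}
Let $\cM\to B$ be a family and $0\in B$.
\begin{enumerate}
\item If $[M_0]^\se\ne0$ in either bordism group, then $M_b$ is nonempty for all $b$ in every irreducible component of $B$ through $0$.
\item If $v=0$ and the family is spin, then every fibre $M_b$ consisting of reduced points satisfies
$$
\#M_b\ \equiv\ \deg\,[M_0]^\vir+2\nu(M_0)\pmod 4 .
$$
\end{enumerate}
\end{cor*}

There is no restriction on the dimension or singularities of $M_0$. For moduli of sheaves, part (1) says that the Chern character stays algebraic along such a family. This is a new criterion of the type of \cite[Theorem 1.13]{BKP} for the variational Hodge conjecture.

The second class is not a consequence of the first, even on a fixed projective 4-fold.

\begin{thm}\label{B}
There is a simply connected projective Calabi-Yau 4-fold $X$, with $H^i(\cO_X)=0$ for $0<i<4$, containing a plane $P$ with the following properties.
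\begin{enumerate}
\item Let $k\ge0$ and $m=k(k+3)/2$. The moduli space $M$ of $\mathrm{PT}_1$ pairs \cite{BKP} with Chern character $\ch\cO_P(k)$ is $\PP^m$. It has odd virtual dimension $2m-1$, and
$$
[M]^\se\ =\ [\PP^m]\ \ne\ 0\quad\text{in }H_{2m}(M,\Z/2).
$$
\item The moduli space of Gieseker stable sheaves with Chern character $5-2\ch\cO_P(1)$ has a connected component $M\cong\PP^2$ which is spin, with $v=0$ and $\nu(M)=1$.
\end{enumerate}
In all these cases $\rho=0$, and the Borisov-Joyce, Oh-Thomas and reduced virtual classes are zero.
\end{thm}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Running examples}\label{run}

Here are two models which we will later realise on $X$. Both have a trivial summand in $\Ob_\R$, so $[M]^\vir=0$.

\subsection*{Odd virtual dimension}
Take $M=\PP^m$ and $\Ob=\cO$, so $v=2m-1$. The bundle $\Ob_\R\otimes\ell=\ell$ has a section vanishing transversally on $\{\mathrm{pt}\}\times M$. By (S2), $[M]^\se=[M]$.

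\subsection*{Virtual dimension zero}
Take $M=\mathrm{Gr}(2,3)\cong\PP^2$ with tautological subbundle $W$, and set
\begin{equation}\label{model}
(\Ob,q)\ =\ (\End W,\ \det).
\end{equation}
Then $v=0$ and $\Ob_\R=\R\oplus\mathfrak{su}(W)$. Since $w_2(\mathfrak{su}(W))=c_1(W)=w_2(M)$ mod 2, the space $M$ is spin in our sense.

We have $c_2(W)=c_2(W^*)=1$. So we can choose smooth sections $a$ of $W$ and $f$ of $W^*$, each having a single zero, near which it is holomorphic and transverse. We take the two zeros to be distinct. The section $f\otimes a$ of $\End W$ is isotropic. At its two zeros the images of its derivative are $f\otimes W$ and $W^*\otimes a$. These belong to opposite families of maximal isotropic subspaces, so $n_+=n_-=1$. By (S2) and Lemma~\ref{simple} below, $\nu(M)=1$.

\begin{rmk}
The modulus 4 in the Corollary cannot be improved. Consider the sections
$$
s_t(x,y)\ =\ \big(x(x-t),\ y(y-t),\ xy,\ -(x-t)(y-t)\big)
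$$
from \cite{KORT}, which are isotropic for the form $X_1X_2+X_3X_4$. For $t\ne0$ they have one zero of each sign. The section $s_0$ is orthogonal to the non-isotropic vector $u=(0,0,1,1)$. So on $\C^4$,
$$
\big(s_t(x,y)+\epsilon u,\ \ s_t(z,w)+i\epsilon u\big)
$$
defines a family over $\{t\epsilon=0\}$. Its fibres have $n_+=n_-=2$ when $t\ne0$, and are empty when $\epsilon\ne0$.
\end{rmk}

\section{Construction}\label{cons}

We first build an isotropic section on a cone over $M$. We then move its circle of real parts from the cone to a manifold, where it can be perturbed.

\subsection{Presentations}
Embed $M$ in a complex manifold $A$, with ideal $I$. Let
$$
C\ =\ C_{M/A}\ \subset\ N\ =\ \operatorname{Spec}\operatorname{Sym}(I/I^2),
$$
and let $d\colon T_A|_M\to N$ be the natural map. At each $x\in M$ the obstruction theory gives
\begin{equation}\label{obs}
\ker d_x\ \cong\ H^0(\TT|_x),\qquad \coker d_x\ \hookrightarrow\ H^1(\TT|_x).
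\end{equation}
Isotropy says that $\mathsf q$ vanishes on the image of $C_x$ in $H^1(\TT|_x)$.

Let $\mathcal C$ be the sheaf of continuous complex functions on $M$. All $\mathcal C$-modules are soft, so vector bundles are projective objects among them. Hence a derived morphism out of a bounded complex of continuous vector bundles is represented by a chain map, unique up to homotopy.

A \emph{presentation} is a complex of continuous vector bundles
$$
R\ =\ \big\{T\xrightarrow{\ a\ }F\xrightarrow{\ b\ }G\big\}
$$
representing $\TT\otimes\mathcal C$, together with a symmetric chain map representing $\mathsf q$ and a chain map representing $\phi$. Symmetry can be arranged by averaging. Explicitly, these chain maps consist of
\begin{itemize}
\item a symmetric form $q$ on $F$ and a map $\kappa\colon T\to G^*$, with $qa=b^*\kappa$;
\item a map $\alpha\colon T_A|_M\to T$ and a continuous fibrewise linear map $\gamma\colon N\to F$, with $\gamma d=a\alpha$ and $b\gamma=0$.
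\end{itemize}
Since $\mathsf q$ is an isomorphism, its mapping cone
$$
0\to T\xrightarrow{(a,\,-\kappa)}F\oplus G^*\xrightarrow{\left(\begin{smallmatrix}q&b^*\\ b&0\end{smallmatrix}\right)}F^*\oplus G\xrightarrow{(a^*,\,-\kappa^*)}T^*\to0
$$
is exact on every fibre. So the middle matrix defines a nondegenerate quadratic form on
$$
E\ :=\ (F\oplus G^*)/T,\qquad r\ :=\ \rk E\ =\ 2\rk G-v .
$$
Choose a maximal positive definite real subbundle $E_\R$, and put
\begin{equation}\label{TR}
\TT_\R\ :=\ G^*-E_\R .
\end{equation}
Here and below, complex bundles are regarded as real ones where necessary. An orientation of $\TT_\R$ is one of $E_\R$, which is an orientation in the sense of \cite{BJ,OT1}.

Define
\begin{align*}
s&\colon\ C\times_MG^*\longrightarrow E,& s(c,g)&=[\gamma c,\,g],\\
\jmath&\colon\ T_A|_M\longrightarrow N\times_MG^*,& \jmath(u)&=(du,\,-\kappa\alpha u).
\end{align*}

\begin{lem}\label{zeros}
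The section $s$ is isotropic, and its zeros lie in the image of $\jmath$. The map $\jmath$ has a continuous fibrewise linear left inverse $\lambda$. Hence $(s,\lambda)$ vanishes exactly on the vertex $M\subset C\times_MG^*$.
\end{lem}

\begin{proof}
The square of $s(c,g)$ is $q(\gamma c,\gamma c)+2\langle g,b\gamma c\rangle$. The first term vanishes by isotropy, and the second because $b\gamma=0$.

Suppose $s(c,g)=0$, so that $(\gamma c,g)=(a\xi,-\kappa\xi)$ for some $\xi\in T$. By \eqref{obs}, $c=du$ for some $u$. Then $a(\xi-\alpha u)=0$. By \eqref{obs} again, we may change $u$ by an element of $\ker d$ so that $\xi=\alpha u$. Thus $(c,g)=\jmath(u)$.

If $\jmath(u)=0$ then $a\alpha u=0=\kappa\alpha u$, so $\alpha u=0$. As $du=0$, \eqref{obs} gives $u=0$. Locally $N$ embeds linearly in a trivial bundle, and there $\jmath$ is an injection of vector bundles. So it has local left inverses, which we patch with a partition of unity.
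\end{proof}

Isotropy means that the real and imaginary parts of $s$ are orthogonal and of equal length. So $|\Re(e^{i\theta}s)|^2=\frac12|s|^2$ for every $\theta$. Therefore
\begin{equation}\label{psi}
\psi_0\ :=\ \big(\Re(e^{i\theta}s),\ \lambda\big)
\end{equation}
is a section of $(E_\R\otimes\ell)\oplus T_A$ over $\bS\times(C\times_MG^*)$, with zero locus the compact set $\bS\times M$.

\subsection{Leaving the cone}\label{leave}
Choose a retraction $\varrho\colon U\to M$ of an open neighbourhood $U\subset A$. Use it to pull $G^*$ and $E_\R$ back to $U$, and give them smooth structures. Let $D\to U\times\C_t$ be the deformation to the normal cone. Its fibres are $D_0=C$ and $D_t=U$ for $t\ne0$. Set
$$
\cY\ :=\ \bS\times(D\times_UG^*)\ \longrightarrow\ \C_t,\qquad \cV\ :=\ (E_\R\otimes\ell)\oplus T_A .
$$
Then $\cY_0$ is the domain of $\psi_0$, while $\cY_t$ is a smooth manifold for $t\ne0$.

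Extend $\psi_0$ to a continuous section $\psi$ of $\cV$ over $\cY$. Choose a compact neighbourhood $K\subset\cY$ of $\bS\times M\subset\cY_0$. The zeros of $\psi$ on the frontier $\partial K$ form a compact set which misses $\cY_0$. So it misses $\cY_t$ for all small $t>0$.

For such $t$, the section $\psi$ has compact zero locus on the manifold $K^\circ\cap\cY_t$. Perturb it near that locus to be smooth and transverse. Its zeros then form a closed manifold $Z$ of dimension $1+2\rk G-r=v+1$. It comes with a map $Z\to\bS\times M$ and a stable isomorphism
\begin{equation}\label{frame}
TZ\oplus(E_\R\otimes\ell)\ \cong\ T\bS\oplus G^*.
\end{equation}
We define
$$
[M]^\se\ :=\ [Z\to M]\ \in\ \mathfrak N_{v+1}(M).
$$

\begin{lem}\label{homotopy}
The bordism class of $Z$, together with \eqref{frame}, is independent of $\psi$, $K$, $t$, $\varrho$ and the perturbation. It is unchanged by homotopies of the presentation, of $\lambda$ and of $E_\R$.
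\end{lem}

\begin{proof}
Two compact neighbourhoods contain the same zeros of $\psi|_{\cY_t}$ when $t$ is small, by the compactness argument above. Two extensions $\psi$ are joined by a linear homotopy. Two retractions are homotopic relative to $M$ after shrinking $U$.

So in all remaining cases we have data over $[0,1]\times\cY$ whose zero locus at $t=0$ is $[0,1]\times\bS\times M$. There are no zeros on $[0,1]\times\partial K$ for small $t$. Choose a path between two small positive values of $t$, and make a transverse perturbation extending the given ones at the ends. Its zeros give the bordism.
\end{proof}

Appendix~\ref{app} shows that the class does not depend on $R$ or $A$ either.

\subsection{Spin}\label{spin}
Suppose $v$ is even and $\TT_\R$ is spin. After stabilising $R$ as in Appendix~\ref{app}, we may assume $r>0$. Then $E_\R$ is oriented and of even rank.

The bundle $G^*-E_\R\otimes\ell$ is the mapping torus of the automorphism $(1,-1)$ of $\TT_\R$. To make it spin we must lift this automorphism to the spin structure. Locally choose an orthogonal complex structure $J$ on $E_\R$ inducing its orientation, and lift along the path $e^{J\theta}$, $0\le\theta\le\pi$. The space of such $J$ is connected, so the lift is independent of $J$ and is globally defined. In other words, the local isomorphisms
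\begin{equation}\label{eJ}
e^{J\theta}\ \colon\ E_\R\ \longrightarrow\ E_\R\otimes\ell
\end{equation}
are declared to preserve spin structures.

Now \eqref{frame} and the bounding spin structure on $\bS$ make $Z$ a spin manifold. This defines $[M]^\se\in\Omega_{v+1}^\spin(M)$.

\section{Deformations and charts}

\subsection*{Proof of (S1)}
It is enough to work locally on $B$, so assume $\cM\subset A\times B$ with $A$ a projective space. Form $N$, $C$ and $D$ for this embedding, with $d\colon T_A\to N$ the relative derivative. Choose a presentation of the relative obstruction theory, and a retraction of a neighbourhood onto $\cM$. The proof of Lemma~\ref{zeros} is pointwise and applies unchanged. It is here that we need isotropy of the \emph{relative} cone. We obtain $\psi_0$, and extend it to $\psi$.

The deformation space of $M_b\subset A$ is a closed subspace of the fibre of $D$ over $b$, and the two agree over $t\ne0$. So the restriction of $\psi$ is one of the choices allowed in defining $[M_b]^\se$. The restricted retraction takes values in $\cM$ rather than $M_b$. But near $M_b$ it is homotopic, relative to $M_b$, to a retraction onto $M_b$, so this makes no difference.

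Pull everything back along a path $[0,1]\to B$ from $b$ to $b'$. The zero locus of $\psi_0$ is compact because $\cM\to B$ is proper. For $t\ne0$, the space $\cY_t$ is a vector bundle over an open subset of $\bS\times A\times[0,1]$, so it is a manifold with boundary. The construction of Section~\ref{leave} therefore gives a bordism over $\cM$ between the manifolds $Z$ for $b$ and $b'$. It satisfies \eqref{frame}, with one extra trivial summand on the right. So it is spin when the family is.\qed

\subsection*{Proof of the Corollary}
Choose a neighbourhood of $M_0$ in $\cM$ which deformation retracts onto $M_0$. Any spin structure on $M_0$ extends over it. By properness it contains the whole family over some connected neighbourhood $B'$ of $0$. Apply (S1) over $B'$ and then retract. This maps $[M_b]^\se$ to $[M_0]^\se\ne0$, so $M_b\ne\emptyset$ for all $b\in B'$. The image of $\cM$ in $B$ is a closed analytic subset, which proves (1).

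For (2), write $\#M_b=(n_+-n_-)+2n_-$. The first term is $\deg\,[M_0]^\vir$, by deformation invariance of the first class. By (S1) and (S5), which is proved below, $n_-\equiv\nu(M_0)$ mod 2.\qed

\subsection*{Proof of (S2)}
Take $A=Y$, and let $R$ be the complex $\{T_Y\to E\to T_Y^*\}|_M$ of the chart. Then $\kappa$ and $\alpha$ are the identity, and $\gamma$ is the inclusion $N\subset E|_M$. The map $[f,g]\mapsto f+ag$ identifies $(F\oplus G^*)/T$ isometrically with $E|_M$. We may take $\lambda(c,g)=-g$.

The term $ag$ in \eqref{psi} can be homotoped to zero without changing the zero locus. The section $s/t$ of the chart extends over $D$, where it restricts to $\gamma$ on $C$. So we may take
$$
\psi\ =\ \big(t^{-1}\Re(e^{i\theta}s),\ -g\big).
$$
Its second component just cuts out the zero section of $G^*$. The resulting isomorphism \eqref{frame} differs from the evident one by a constant matrix in $GL_2(\C)$ acting on $T_Y\oplus T_Y$. This is homotopic to the identity.

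If $M$ is smooth then the cohomology sheaves of $\TT$ are locally free. So $\TT\otimes\mathcal C$ has the presentation $\{T_M\to\Ob\to T_M^*\}$ with zero differentials, and the same argument applies with $Y=M$ and $s=0$.\qed

\section{Homology}

Here we prove (S3) and (S4). Take $A$ to be projective and $R$ to be an algebraic resolution, so that $C':=C\times_MG^*$ is an algebraic cone over $M$. The chain maps may still be merely continuous.

For small $t>0$, the part of $\cY$ over $[0,t]$ is a Borel-Moore chain with boundary $[\cY_t]-[\cY_0]$. So the mod 2 homology class of $Z$ is the localised Euler class of $(\cV,\psi_0)$, capped with $[\bS\times C']$.

Set $E'=E\oplus T_A\oplus T_A^*$, with the hyperbolic form on the last two summands, and let $r'=\rk E'$. The section $s'=(s,\lambda,0)$ is isotropic and vanishes only on $M$. Its real parts $\Re(e^{i\theta}s')$ correspond to $\psi_0$ under the isomorphism $e^{i\theta}\colon T_A\to T_A\otimes\ell$.

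We now compactify, using the device of \cite{OT1,KORT}. Let $p\colon\overline C=\PP(C'\oplus\cO)\to M$ be the projective completion, and $h=c_1(\cO(1))$. Give $\C^2$ the hyperbolic form. Since $s'$ is fibrewise linear, the formula $(c,z)\mapsto(s'(c),z,0)$ defines an isotropic line subbundle
$$
\cO(-1)\ \subset\ E'\oplus\C^2 .
$$
Put $\overline E=\cO(-1)^\perp/\cO(-1)$. The vector $(0,-1,0)$ defines an isotropic section $\overline s$ of $\overline E$ which vanishes only on $M$. Over $C'$, the isometry $e\mapsto(e,0,-q(e,s'))$ identifies $(E',s')$ with $(\overline E,\overline s)$.

So we may use the ordinary Euler class of $\overline E_\R\otimes\ell$ on the compact space $\bS\times\overline C$. Mod 2 this class is $w_{r'}(\overline E_\R)+w_1(\ell)\,w_{r'-1}(\overline E_\R)$. Pushing forward gives
$$
[M]^\se\ =\ p_*\big(w_{r'-1}(\overline E_\R)\cap[\overline C]\big).
$$
Now $\overline E_\R\oplus\cO(-1)\cong E_\R\oplus T_A\oplus\R^2$, so $w(\overline E_\R)=w(E_\R)\,c(T_A)\,(1+h)^{-1}$ mod 2. By the definition of Segre classes \cite[Section 4.1]{Fu},
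$$
p_*\big((1+h)^{-1}\cap[\overline C]\big)\ =\ c(G^*)^{-1}\cap s(M,A)\pmod2 .
$$
Since $c_F(M)=c(T_A)\cap s(M,A)$, this proves (S3).

If $\dim M=0$ then $w(\TT_\R)=1$ and $c_F(M)=\sum_x e(I_x)[x]$ by \cite[Section 4.3]{Fu}. This gives (S4).\qed

\section{Isolated zeros}

Let $s$ be a holomorphic isotropic section of a trivial oriented bundle $E$ of rank $2n$, defined near a closed ball $\overline B\subset\C^n$ and vanishing only at $0$. Stabilising, we may assume $n\ge2$. Split $E=\Lambda\oplus\Lambda^*$ with $\Lambda$ positive and maximal isotropic, and write $s=(\sigma,\tau)$. Isotropy means $\tau(\sigma)=0$.

A Hermitian metric on $\Lambda$ gives an antilinear isomorphism $\tau\mapsto\tau^\dagger$ from $\Lambda^*$ to $\Lambda$, and an oriented identification $E_\R\cong\Lambda$. Under it,
$$
2\Re(e^{i\theta}s)\ =\ e^{i\theta}\sigma+e^{-i\theta}\tau^\dagger,\qquad \sigma\perp\tau^\dagger .
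$$
In the spin trivialisation \eqref{eJ} with $J=i$, this section becomes
\begin{equation}\label{Phi}
\Phi(u,x)\ =\ \sigma(x)+u\,\tau(x)^\dagger,\qquad u=e^{-2i\theta}.
\end{equation}
By (S2), $\nu$ is the spin bordism class of the zeros of a perturbation of $\Phi$ on $\{|u|=1\}\times B$.

\begin{lem}\label{simple}
A positive simple zero contributes $0$ to $\nu$, and a negative one contributes $1$.
\end{lem}

\begin{proof}
By rescaling we may replace $s$ by its derivative at the zero. Since $SO(2n,\C)$ and $GL(n,\C)$ are connected, it suffices to treat one linear section of each sign. For $s=(x,0)$ we have $\Phi=x$, so $Z=\bS$ with its bounding spin structure. For the negative section with $\sigma=(x_1,\dots,x_{n-1},0)$ and $\tau=(0,\dots,0,x_n)$ we have
$$
\Phi\ =\ (x_1,\dots,x_{n-1},\,u\bar x_n).
$$
Again $Z=\bS$, but now its framing is twisted by the generator of $\pi_1(SO)$. This gives the nonbounding spin structure.
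\end{proof}

This proves (S5). For (S6) we cannot assume that $s$ deforms holomorphically to simple zeros. Instead we compare both sides with the order of a differential on a curve.

The group $SO(2n,\C)$ acts transitively on the nonzero isotropic vectors. So for a generic choice of splitting, $s$ is transverse to $\Lambda^*$ inside the isotropic cone, away from $0\in\C^n$. Then $Z(\sigma)\smallsetminus\{0\}$ is a smooth reduced curve $\Gamma^\circ$, possibly empty near $0$. Let $\Gamma$ be its closure. Shrink $B$ so that $\partial B$ meets $\Gamma$ transversally, in one circle for each branch.

Along $\Gamma^\circ$ we have an exact sequence
\begin{equation}\label{four}
0\longrightarrow T_{\Gamma^\circ}\longrightarrow\C^n\xrightarrow{\ d\sigma\ }\Lambda\xrightarrow{\ \tau\ }\C\longrightarrow0 .
\end{equation}
Fix a volume form on $\Lambda$. The determinant of \eqref{four} defines a nowhere zero holomorphic 1-form $\eta$ on $\Gamma^\circ$. To describe it locally, choose a unimodular holomorphic frame of $\Lambda$ in which $\tau=(0,\dots,0,1)$. Isotropy forces $\sigma=(y_1,\dots,y_{n-1},0)$ for some functions $y_i$. Then, up to a universal sign,
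\begin{equation}\label{eta}
\eta\ =\ \frac{dx_1\wedge\dots\wedge dx_n}{dy_1\wedge\dots\wedge dy_{n-1}}\,.
\end{equation}

\begin{prop}\label{curve}
The form $\eta$ is meromorphic on the normalisation of $\Gamma$. Let $\ord\eta$ be the sum of its orders at the points over $0$, and let $\delta$ be the delta invariant of $\Gamma$ at $0$. Then
$$
\length\cH^-\ =\ \ord\eta+2\delta,\qquad\qquad \nu\ =\ \ord\eta\pmod2 .
$$
If $\Gamma$ is empty, then $\cH^-=0$ and $\nu=0$.
\end{prop}

\begin{proof}
The Clifford complex is $\bigwedge^\bullet\Lambda^*\otimes\cO$ with differential $\sigma\lrcorner+\tau\wedge$, and $\cH^-$ is its odd cohomology. We first take the Koszul homology $H_i$ of $\sigma\lrcorner$.

If $\Gamma$ is empty then only $H_0$ is nonzero, so $\cH^-=0$. Otherwise the ideal $(\sigma)$ has height $n-1$. By \cite[Theorem 1.6.16]{BH}, $H_i=0$ for $i\ge2$ and
$$
H_1\ \cong\ \Ext^{n-1}(\cO/(\sigma),\cO)\ =\ \Ext^{n-1}(\cO_\Gamma,\cO)\ =\ \omega_\Gamma .
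$$
The middle equality holds because the kernel of $\cO/(\sigma)\to\cO_\Gamma$ has finite length. The section $\tau$ is a Koszul 1-cycle. The isomorphism is natural under unimodular changes of frame, so \eqref{eta} shows that it takes $[\tau]$ to $\pm\eta$. In particular $\eta$ is meromorphic on the normalisation $\widetilde\Gamma$.

In the spectral sequence from Koszul homology to Clifford cohomology, the only remaining differential is $\tau\wedge\colon H_0\to H_1$. So
$$
\cH^-\ \cong\ \omega_\Gamma/\cO_\Gamma\,\eta .
$$
The inclusions $\omega_{\widetilde\Gamma}\subset\omega_\Gamma$ and $\cO_\Gamma\,\eta\subset\cO_{\widetilde\Gamma}\,\eta$ both have colength $\delta$. The relative length of $\omega_{\widetilde\Gamma}$ and $\cO_{\widetilde\Gamma}\,\eta$ is $\ord\eta$. Adding these gives the first formula.

For the second, extend \eqref{Phi} over the disc $\Delta=\{|u|\le1\}$, which induces the chosen spin structure on $\bS$. The boundary of $\Delta\times\overline B$ has two faces, $\partial\Delta\times\overline B$ and $\Delta\times\partial B$. The map $\Phi$ has no zeros on their intersection. So the zeros of a generic perturbation of $\Phi$ give a spin bordism between its zeros on the two faces.

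The first face gives $\nu$. On the second, $\sigma\perp\tau^\dagger$ implies that $\Phi=0$ exactly when $u=0$ and $\sigma=0$. So the zero locus there is the link $\Gamma\cap\partial B$.

Along $\{0\}\times\Gamma^\circ$ the derivative of $\Phi$ is the complex linear map $d\sigma+\tau^\dagger du$. By \eqref{four} it is onto, with kernel $T_{\Gamma^\circ}$. Thus no perturbation is needed on the second face, and the spin structure on the link is restricted from $\Gamma^\circ$. This spin structure comes from the trivialisation of $T_{\Gamma^\circ}$ given by the determinant of
$$
0\longrightarrow T_{\Gamma^\circ}\longrightarrow\C^n\oplus\C\longrightarrow\Lambda\longrightarrow0 .
$$
Up to a constant, that determinant differs from the determinant of \eqref{four} by the positive function $\tau(\tau^\dagger)$. So the spin structure is the square root of the canonical bundle in which $\eta$ has a square root.

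On a branch with coordinate $z$ on which $\eta$ has order $k$, this is the spin structure defined by $\sqrt{z^k\,dz}$. It extends over $z=0$ if and only if $k$ is even. Hence the corresponding circle has class $k\in\Omega^\spin_1=\Z/2$. Summing over the branches completes the proof.
\end{proof}

This gives the first statement of (S6). For the second, write the class of $s$ in \eqref{pi} as $n_+\lambda_++n_-\lambda_-$ with $n_\pm\ge0$. Then $s|_{\partial B}$ extends to a continuous isotropic section on $\overline B$ with $n_+$ positive and $n_-$ negative simple zeros. Lemma~\ref{simple} and Proposition~\ref{curve} give $n_-\equiv\length\cH^-$ mod 2. By (V4), $n_+-n_-=\length\cH^+-\length\cH^-$. These two facts determine the class in \eqref{pi}.\qed

\section{Applications to Calabi-Yau 4-folds}

We now prove Theorem~\ref{B}. We need a plane with normal bundle $\Omega_{\PP^2}$ whose class stays Hodge to first order in every direction. Without the last condition, the first invariant would already be visible to the reduced theory.

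\subsection{The 4-fold}
Let $\mathsf E_1,\mathsf E_2$ be elliptic curves. Let $\mathsf K$ be the generalised Kummer 4-fold of length 3 subschemes of $\mathsf E_1\times\mathsf E_2$ with sum zero. It is simply connected and hyperk\"ahler \cite{Be}, with symplectic form $\omega$.

For $t\in\mathsf E_2[3]$, the subschemes contained in $\mathsf E_1\times\{t\}$ form a plane $P_t\subset\mathsf K$; compare \cite{HT}. These nine planes are disjoint. They are Lagrangian, so they have normal bundle $\Omega_{\PP^2}$ and self-intersection 3.

Translations by 3-torsion points permute the $P_t$ transitively. They act trivially on $H^2(\mathsf K,\C)$, because every such class is restricted from the Hilbert scheme \cite{Be}. Therefore
\begin{equation}\label{lines}
\text{lines in all of the $P_t$ have the same class in }H_2(\mathsf K,\mathbb Q).
\end{equation}

The automorphism $(1,-1)$ of $\mathsf E_1\times\mathsf E_2$ induces an involution $\iota$ of $\mathsf K$ with $\iota^*\omega=-\omega$. Its fixed locus is a nonempty smooth Lagrangian surface. Let $\widetilde{\mathsf K}$ be the blow up along it, and set
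$$
X\ :=\ \widetilde{\mathsf K}/\iota .
$$
This is an instance of the construction of \cite{CGM}. The variety $X$ is a crepant resolution of $\mathsf K/\iota$, and $\omega^2$ descends to a holomorphic volume form on it. It is simply connected since $\iota$ has fixed points. Taking $\iota$-invariants gives $H^i(\cO_X)=0$ for $0<i<4$.

Fix $t\ne0$. Then $\iota$ exchanges the disjoint planes $P_t$ and $P_{-t}$, so they miss the fixed locus. Their common image is a plane $P\subset X$ with $N_P\cong\Omega_P$.

\begin{lem}\label{rho}
The obstruction map $H^1(T_X)\to H^1(N_P)$ is zero. Hence $\rho=0$ whenever $\ch_2$ is a multiple of $[P]$.
\end{lem}

\begin{proof}
Identify $T_X$ with $\Omega^3_X$, and pull a class in $H^1(\Omega_X^3)$ back to $\widetilde{\mathsf K}$. By the blow up formula, away from the exceptional divisor it agrees with an $\iota$-invariant class in $H^1(\Omega^3_{\mathsf K})$. Wedging with $\omega$ is an isomorphism $\Omega^1_{\mathsf K}\cong\Omega^3_{\mathsf K}$. So this class is $\omega\wedge\beta$ for some $\beta\in H^{1,1}(\mathsf K)$ with $\iota^*\beta=-\beta$.

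Up to a nonzero constant, the obstruction is $\beta|_{P_t}\in H^1(\Omega_{P_t})$. By anti-invariance, $\beta$ has opposite degrees on lines in $P_t$ and $P_{-t}$. By \eqref{lines} these degrees are equal. So both are zero.

Thus $P$ deforms to first order in every direction, and its class stays Hodge to first order.
\end{proof}

\begin{lem}\label{unique}
The only pure sheaf on $X$ with Chern character $\ch\cO_P(k)$ is $\cO_P(k)$.
\end{lem}

\begin{proof}
Let $\Sigma$ be its support cycle, which is effective and homologous to $P$. Pull $\Sigma$ back to $\widetilde{\mathsf K}$ and push it forward to $\mathsf K$. We obtain an effective cycle $\Sigma'$ homologous to $P_t+P_{-t}$.

Projecting to $\mathsf E_i$ defines maps $\pi_i\colon\mathsf K\to|3\cdot0_{\mathsf E_i}|\cong\PP^2$. The map $\pi_2$ contracts $P_{\pm t}$ to points, so $\pi_2^*\cO(1)\cdot H\cdot\Sigma'=0$ for $H$ ample. Hence every component of $\Sigma'$ lies in a fibre of $\pi_2$.

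Consider the fibre over a divisor supported on three, two or one distinct points. It has exactly one component on which $\pi_1$ is dominant, and $\pi_1$ has degree $6$, $3$ or $1$ on it respectively. In the last case the component is one of the nine planes. Since $\pi_1$ has degree 2 on $\Sigma'$, we get $\Sigma'\ge P_a+P_{a'}$ for some $a,a'$.

By \eqref{lines} all nine planes have the same $H$-degree, so $\Sigma'=P_a+P_{a'}$. Intersecting with $P_{\pm t}$ shows that $\{a,a'\}=\{t,-t\}$. Thus $\Sigma\ge P$, and so $\Sigma=P$.

The sheaf is therefore torsion free of rank one on $P$. It has the Hilbert polynomial of $\cO_P(k)$, so it is $\cO_P(k)$.
\end{proof}

\subsection{The moduli spaces}
Let $k\ge0$ and $V=H^0(\cO_P(k))$. For vector spaces $U$ and $W$, consider a complex in degrees 0 and 1 of the form
$$
I^\bullet\ =\ \big\{U\otimes\cO_X\longrightarrow W\otimes\cO_P(k)\big\}.
$$
Since $H^i(\bigwedge^jN_P)=H^{j,i}(\PP^2)$, the space $\Ext^*(\cO_P,\cO_P)$ is $\C$ in degrees $0,2,4$ and zero otherwise. So the only nonzero terms in the spectral sequence for $\Ext^*(I^\bullet,I^\bullet)$ are
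\begin{gather*}
E_1^{0,0}=\End U\oplus\End W,\qquad E_1^{1,0}=\Hom(U,W\otimes V),\\
E_1^{0,2}=\End W\otimes\Ext^2(\cO_P,\cO_P),
\end{gather*}
together with the Serre duals $E_1^{0,4}$ and $E_1^{-1,4}$ of the first two. For degree reasons,
\begin{equation}\label{exts}
\Ext^1(I^\bullet,I^\bullet)=\coker\big(E_1^{0,0}\to E_1^{1,0}\big),\qquad \Ext^2(I^\bullet,I^\bullet)\cong\End W .
\end{equation}
The same computation works in families.

\subsection*{Pairs}
A $\mathrm{PT}_1$ pair is a pure 2-dimensional sheaf with a section whose cokernel has dimension at most 1. These pairs have a projective moduli space, which is open in the moduli space of simple complexes with trivial determinant \cite[Theorems 1.3 and 1.4]{BKP}.

By Lemma~\ref{unique}, the points of our moduli space $M$ are those of $\PP(V)=\PP^m$. Apply \eqref{exts} with $U=W=\C$. It shows that the tangent spaces have dimension $m$, so $M=\PP^m$, and that $\Ob=\cO$. This is the first model of Section~\ref{run}, which proves Theorem~\ref{B}(1).

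\subsection*{Stable sheaves}
Take $k=1$, so that $\dim V=3$. For each 2-dimensional subspace $W\subset V^*$, let $U\subset W\otimes V$ be the 5-dimensional kernel of the pairing.

The evaluation map $U\otimes\cO_X\to W\otimes\cO_P(1)$ is onto. Indeed, if it failed to be onto at $x\in P$, then $U$ would contain $W\otimes H^0(I_x(1))$. But then $W$ would lie in the line spanned by evaluation at $x$. So $I^\bullet$ is quasi-isomorphic to a torsion free sheaf $\mathcal F_W$ of rank 5.

We claim that $\mathcal F_W$ is Gieseker stable for any polarisation. Its subsheaves have slope at most $0$. A proper saturated subsheaf of slope $0$ has the form $\mathcal F_W\cap(U'\otimes\cO_X)$ with $0\ne U'\subsetneq U$. It has $\ch_2=-j[P]$, where $j\in\{1,2\}$ is the rank on $P$ of the image of $U'\otimes\cO_X$. So it suffices to show that $j/\dim U'>2/5$.

This can fail only if $j=1$ and $\dim U'\ge3$. In that case the image saturates to a line bundle in $W\otimes\cO_P(1)$ with at least three sections. This line bundle must be $f\otimes\cO_P(1)$ for some $0\ne f\in W$. Then $f\otimes V\subset U$, which is impossible since $f\ne0$ in $V^*$. This proves the claim.

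The inclusion $\mathcal F_W\subset\mathcal F_W^{**}=U\otimes\cO_X$ and its cokernel recover $W\subset V^*$. So $\mathrm{Gr}(2,V^*)$ injects into the moduli space. By \eqref{exts}, the tangent spaces along its image have dimension $30-25-4+1=2$. Hence the image is a smooth connected component $M\cong\PP^2$, and $\Ob\cong\End W$.

The nondegenerate holomorphic quadratic forms on $\End W$ form the complement of a hypersurface in a complex vector space, which is connected. So by (S2) we may replace the Serre duality form by $\det$. This gives the model \eqref{model}, so $M$ is spin and $\nu(M)=1$.

In both parts $\Ob_\R$ has a nowhere zero section, so the Borisov-Joyce class vanishes. The Oh-Thomas class is zero by definition in part (1). In part (2) it is a 0-cycle of degree zero on $\PP^2$, so it vanishes too. By Lemma~\ref{rho} the reduced classes are the ordinary ones. This completes the proof of Theorem~\ref{B}.\qed

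\section{Morals}

Counting sheaves on a Calabi-Yau 4-fold does resemble real counting, as argued in \cite{KORT}. But there is a whole circle of real counting problems, and holomorphic deformations preserve its monodromy. A fibre of $Z\to\bS$ represents the first virtual class, by \cite{OT2}. The total space represents the second. It can be nonzero in odd virtual dimension, and it can prevent a positive and a negative point from cancelling.

The numbers $\mu$ and $\nu$ are only mod 2 invariants, and $\nu$ requires a spin structure, which not every moduli space has. Our global construction is topological, although (S3), (S4) and (S6) give algebraic formulae in many cases. We have not found an algebraic formula for $\nu$ on a general moduli space of positive dimension. The form of (S6) suggests that it should be the parity of the dimension of a cohomology group, as for theta characteristics.

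\appendix
\section{Independence of choices}\label{app}

We finish the proof of Theorem~\ref{A} by comparing different presentations and embeddings. Each move below identifies the virtual bundles $\TT_\R$, and spin structures are transported along these identifications.

\subsection*{Chain maps}
For fixed $R$ and $A$, the representatives $(q,\kappa,\alpha,\gamma)$ of $\mathsf q$ and $\phi$ form a convex set. Along a segment in this set, choices of $\lambda$ and $E_\R$ at the two ends extend over $M\times[0,1]$. So Lemma~\ref{homotopy} applies.

\subsection*{Stabilisation}
Let $L$ be a vector bundle. We may add to $R$ either of the contractible complexes
\begin{equation}\label{elem}
\{L\xrightarrow{\ 1\ }L\longrightarrow0\},\qquad\{0\longrightarrow L\xrightarrow{\ 1\ }L\},
\end{equation}
extending $q,\kappa,\alpha,\gamma$ and $\lambda$ by zero.

The first changes none of $G^*$, $E$, $s$ or $\lambda$. The second adds $L^*$ to $G^*$, and adds the hyperbolic bundle $L\oplus L^*$ to $E$. Identify the real part of this hyperbolic bundle with $L^*$. The new component of $\psi$ is then the isomorphism
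$$
e^{i\theta}\ \colon\ L^*\ \longrightarrow\ L^*\otimes\ell .
$$
So $Z$ is unchanged. This isomorphism has the form \eqref{eJ}, so the spin structure on $Z$ is unchanged too.

\subsection*{Resolutions}
Two presentations are related by a homotopy equivalence $R\to R'=\{T'\to F'\to G'\}$. Add to $R$ the first complex of \eqref{elem} with $L=T'$, and the second with $L=F'$. Map these to $R'$ in the evident way.

The resulting homotopy equivalence is onto in degrees 0 and 1. It is also onto in degree 2, because it is onto on $H^2$ of every fibre. Its kernel is an exact three term complex of vector bundles. So the kernel splits off, and is a sum of complexes \eqref{elem}.

Thus $R$ and $R'$ become isomorphic after stabilisation, compatibly with their identifications with $\TT\otimes\mathcal C$. The two previous steps now show that they define the same class.

\subsection*{Embeddings}
Given two embeddings of $M$, we compare each with their product. So let $M\subset A'=A\times A''$, and suppose the projection $p\colon A'\to A$ embeds $M$ in $A$. Composing with $p$ turns a presentation and retraction for $A$ into ones for $A'$.

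The induced map $N'\to N$ is a $T_{A''}$-torsor. As left inverse of $\jmath'$ we may take $(\lambda\circ p,\,\lambda'')$, where $\lambda''$ is the $T_{A''}$-component of any left inverse. Then $\lambda''$ is an affine isomorphism on each fibre of the torsor.

Locally along $M$, choose holomorphic coordinates $y_1,\dots,y_k$ on the fibres of $p$ which vanish on $M$. The functions $y_i/t$ identify $D'$ locally with an open subset of $D\times\C^k$. Extend the coefficients of the affine map $\lambda''$ continuously, and patch using a partition of unity pulled back from $\cY$. This extends $\lambda''$ to a neighbourhood of $\bS\times M$ in $\cY'$. The extension is smooth along the fibres of $\cY'\to\cY$, with continuous fibrewise derivative.

By the implicit function theorem, its zero locus near $\bS\times M$ is a section of $\cY'\to\cY$. For small $t>0$, the fibrewise derivative along this section is close to $t^{-1}\mathrm{id}_{T_{A''}}$. For fixed $t$, these properties survive a smooth approximation which is $C^1$-close along the fibres.

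Now use the extension $\psi'=(\psi\circ p,\,\lambda'')$. Its last component cuts out a copy of $\cY_t$ transversally, and cancels the additional summand $T_{A''}$. On that copy the first component is $\psi$. So we obtain the same manifold $Z$, with the same stable isomorphism \eqref{frame} up to homotopy.\qed

\end{document}
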